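# Global well-posedness of the two-dimensional Navier–Stokes–Maxwell system in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the incompressible Navier–Stokes–Maxwell system with Ohm's law on $\mathbb R^2$ has a global solution for every initial datum of finite energy. The solution is unique among all finite-energy weak solutions, satisfies the energy equality, and depends on the datum in a locally Lipschitz way. As the speed of light tends to infinity, it converges strongly to the solution of the MHD equations. The main step is a new a priori estimate: the energy alone controls the velocity as a multiplier of free electromagnetic waves.

## 1. Introduction

We study the system

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=j\times B, &&\nabla\cdot u=0,\\
&c^{-1}\partial_tE-\nabla\times B=-j, &&j=\sigma(cE+u\times B),\\
&c^{-1}\partial_tB+\nabla\times E=0, &&\nabla\cdot B=0.
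\end{aligned}\tag{NSM}
$$

Here $x\in\mathbb R^2$, the fields take values in $\mathbb R^3$, $\nabla=(\partial_1,\partial_2,0)$, and $\nu,\sigma,c>0$. Write $U=(u,E,B)$ and let $\|\cdot\|$ be the $L^2(\mathbb R^2)$ norm. Smooth solutions satisfy

$$
\tfrac12\|U(t)\|^2+\int_0^t\big(\nu\|\nabla u\|^2+\sigma^{-1}\|j\|^2\big)\,d\tau=\tfrac12\|U(0)\|^2.\tag{1.1}
$$

When Maxwell's equations are coupled to a viscous fluid, the fields are damped but not smoothed. Duan [D] analysed this in detail for a compressible model near equilibrium, and remarked that his method should apply to small solutions of (NSM). For large solutions, the basic question is whether Leray's theory survives the coupling: does every finite-energy datum generate a global solution? The obstacle is that (1.1) gives no compactness for either factor of the Lorentz force $j\times B$.

### Previous results

- Masmoudi [M] proved global existence and uniqueness for $u_0\in L^2$ and $E_0,B_0\in H^s$, $s>0$.
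- Ibrahim–Keraani [IK] and Germain–Ibrahim–Masmoudi [GIM] treated fields in a logarithmic space $L^2_{\log}\subsetneq L^2$, for small data or short times. Miao–Zheng [MZ] gave a global result for large fields in that space.
- Arsénio–Ibrahim–Masmoudi [AIM] studied the limit $c\to\infty$ of finite-energy solutions, assuming their existence and an additional bound. Arsénio–Gallagher [AG] obtained estimates uniform in $c$, and weak convergence to MHD, under $H^s$ control of the initial fields.
- Yu [Y] constructed finite-energy solutions of a one-dimensional compressible analogue.

The case of $L^2$ data is stated as open in [GIM] and [AG]. The September 2026 paper [HIS] calls it "one of the central open problems" for the system. We solve it in two dimensions. The three-dimensional problem remains open.

### Results

Let $\mathcal H=\{(u,E,B)\in L^2:\nabla\cdot u=\nabla\cdot B=0\}$, and let $\mathbb P$ be the Leray projection.

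A **finite-energy solution** on $[0,T]$ is a weakly continuous map $U:[0,T]\to\mathcal H$ such that $\nabla u$ and $j=\sigma(cE+u\times B)$ belong to $L^2((0,T)\times\mathbb R^2)$, and such that Maxwell's equations and

$$\partial_tu-\nu\Delta u=\mathbb P(j\times B-u\cdot\nabla u)$$

hold in distributions. The right side is defined because $L^1\subset H^{-2}$. No energy inequality is assumed.

**Theorem 1.** *Let $U_0\in\mathcal H$.*

**(a)** *For every $T>0$, (NSM) has exactly one finite-energy solution on $[0,T]$ with $U(0)=U_0$.*

**(b)** *The resulting global solution belongs to $C([0,\infty);\mathcal H)$ and satisfies (1.1) for all $t$.*

**(c)** *If $U,\tilde U$ are solutions whose data have norm at most $R$, then*

$$
\|(U-\tilde U)(t)\|^2+\int_0^t\big(\|\nabla(u-\tilde u)\|^2+\|j-\tilde j\|^2\big)\,d\tau\le Ce^{Ct}\|(U-\tilde U)(0)\|^2,
$$

*where $C=C(R,\nu,\sigma,c)$.*

**Theorem 2.** *Fix $\nu,\sigma$. Let $U_c$ solve (NSM) with speed of light $c$, and suppose that $U_c(0)\to(u_0,E_0,B_0)$ in $\mathcal H$ as $c\to\infty$. Let $(u,B)$ be the Leray solution of*

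$$
\begin{aligned}
&\partial_tu-\nu\Delta u=\mathbb P\big((\nabla\times B)\times B-u\cdot\nabla u\big),\\
&\partial_tB-\sigma^{-1}\Delta B=\nabla\times(u\times B)
\end{aligned}\tag{MHD}
$$

*with data $(u_0,B_0)$. Then for every $T$,*

$$(u_c,\;E_c-e^{-\sigma c^2t}E_0,\;B_c)\to(u,0,B)\quad\text{in }C([0,T];L^2),$$

*and $\nabla u_c\to\nabla u$ in $L^2((0,T)\times\mathbb R^2)$.*

Section 8 extends both theorems to the solenoidal form of Ohm's law.

### Method

Earlier approaches bound $u$ in $L^1_tL^\infty_x$ or $L^2_tL^\infty_x$, using extra regularity of the fields. We instead prove $\|\,|u|H\|_{L^2_{t,x}}\le C\|H(0)\|$ for every free Maxwell wave $H$.

The mechanism is that a concentrated wave drags the fluid towards its own velocity $a$, so $u-a$ obeys a favourable local energy inequality. We weight this inequality by the logarithmic potential of $|H|^2$, and take $a$ to be the local velocity of $H$. The source term is then a null form. The leading pressure term is cancelled by a correction to the energy.

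Several ingredients have classical antecedents: null forms [KM], the change of variables behind local smoothing [KPV], interaction functionals [PV], fundamental solutions as energy weights [MM], and the boundedness of the angular part of the planar Stokes kernel (compare [Mz]).

## 2. Preliminaries

The substitution $U(t,x)=c\,U^\sharp(c^2t/\nu,cx/\nu)$ replaces $(\nu,c,\sigma)$ by $(1,1,\nu\sigma)$. We therefore take $\nu=c=1$ in Sections 2–6. All constants may depend on $\sigma$. We write $L^pL^q=L^p(0,T;L^q(\mathbb R^2))$.

In Sections 2–5, $U$ is an arbitrary finite-energy solution on $[0,T]$, where $T\le1$, and

$$\|U\|_{L^\infty L^2}+\|\nabla u\|_{L^2L^2}+\|j\|_{L^2L^2}\le R.\tag{2.1}$$

Put $f=j\times B\in L^2L^1$. Ohm's law gives $u\times B\in L^2L^2$, so $f\cdot u\in L^1L^1$. The Gagliardo–Nirenberg inequality

$$\|u\|_{L^r}\lesssim\|u\|^{2/r}\|\nabla u\|^{1-2/r}\qquad(2\le r<\infty)\tag{2.2}$$

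gives $u\in L^4L^4$ and $u\cdot\nabla u\in L^{4/3}L^{4/3}$.

### Heat and Stokes kernels

Let $g_s(x)=(4\pi s)^{-1}e^{-|x|^2/4s}$. **A superscript $s$, $t$ or $\varepsilon$ denotes heat smoothing in space:** $h^s=g_s*h$. Set $G_t=\int_0^tg_s\,ds$. Restricting this integral to $s\ge|x|^2$ shows that

$$\log(1+t/|x|^2)\lesssim1+G_t(x).\tag{2.3}$$

The momentum equation is

$$\partial_tu-\Delta u=f-\nabla p_1+\mathcal C,\qquad\mathcal C=-\nabla\cdot(u\otimes u)-\nabla p_0,\tag{2.4}$$

where

$$p_0=(-\Delta)^{-1}\partial_i\partial_k(u_iu_k),\qquad p_1(x)=\int\frac{(x-z)\cdot f(z)}{2\pi|x-z|^2}\,dz.$$

Thus $p_0\in L^2L^2$ and $p_1\in L^2(L^{3/2}+L^3)$.

Let $\Pi=\operatorname{diag}(1,1,0)$ and $\Lambda=I-\frac12\Pi$. Define a matrix kernel $K_s$ by

$$K_s*f=\Pi f^s-2\nabla p_1^s,\qquad\text{so that}\qquad e^{s\Delta}\mathbb Pf=\Lambda f^s+\tfrac12K_s*f.\tag{2.5}$$

With $\rho=|x|^2/4s$, we have $\nabla\Delta^{-1}g_s=x(1-e^{-\rho})/(2\pi|x|^2)$. Differentiating gives

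$$
K_s(x)=\frac{1-(1+\rho)e^{-\rho}}{\pi|x|^2}\Big(2\frac{x\otimes x}{|x|^2}-\Pi\Big),\qquad
|K_s(x)|\lesssim k(s,x):=\frac{|x|^2}{(s+|x|^2)^2}.\tag{2.6}
$$

Note that $\int_0^\infty k(s,x)\,ds=1$ for $x\ne0$, whereas $G_t$ has a logarithmic singularity.

The first part of the next lemma is standard; compare [GIM].

**Lemma 2.1.** *Let $\partial_tz-\Delta z=\mathbb P(h+\phi)$ and $z(0)=z_0$. If $\phi=0$, then*

$$\|z\|_{L^2L^\infty}\lesssim\|z_0\|+\|h\|_{L^{4/3}L^{4/3}}.$$

*In general,*

$$\|e^{t\Delta}z(t)\|_{L^2L^\infty}\lesssim\|z_0\|+\|h\|_{L^{4/3}L^{4/3}}+\|\phi\|_{L^2L^1}.$$

*The constants do not depend on $T$.*

*Proof.* Schur's test with the weight $|\xi|^{-1}$ gives

$$\int_0^\infty\|e^{t\Delta}z_0\|_{L^\infty}^2dt\lesssim\iint\frac{|\hat z_0(\xi)||\hat z_0(\eta)|}{|\xi|^2+|\eta|^2}\,d\xi\,d\eta\lesssim\|z_0\|^2.$$

For $h$, use $\|e^{s\Delta}\mathbb Ph\|_{L^\infty}\lesssim s^{-3/4}\|h\|_{L^{4/3}}$ and the Hardy–Littlewood–Sobolev inequality in time. The contribution of $\phi$ to $e^{t\Delta}z(t)$ is bounded pointwise by $Ct^{-1}\int_0^t\|\phi\|_{L^1}d\tau$, and Hardy's inequality applies. ∎

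### Free waves

Put $F=E+iB$. Maxwell's equations become $\partial_tF=-i\nabla\times F-j$. In terms of the unitary group $S(t)=e^{-it\nabla\times}$,

$$F(t)=S(t)F(0)-\int_0^tS(t-\tau)j(\tau)\,d\tau.\tag{2.7}$$

A *free wave* is a function $H(t)=S(t)H_0$ with $H_0\in L^2(\mathbb R^2;\mathbb C^3)$ and $\nabla\cdot H_0=0$. For a measurable function $a$ on $(0,T)\times\mathbb R^2$, define

$$\|a\|_M=\sup\big\{\|\,|a|H\|_{L^2L^2}:H\text{ a free wave},\ \|H_0\|=1\big\}.$$

By density and Fatou's lemma, it suffices to take $H_0\in C_c^\infty$. Then $H$ is smooth and compactly supported in $x$. The norm is invariant under spatial translations, so

$$\|a^\varepsilon\|_M\le\|a\|_M\le\|a\|_{L^2L^\infty}.$$

Since $B=\operatorname{Im}\mathbb PF$, formula (2.7) and Minkowski's inequality give

$$\|\,|a|B\|_{L^2L^2}\le\|a\|_M\big(\|F(0)\|+\|j\|_{L^1L^2}\big).\tag{2.8}$$

This uses only the linear Maxwell equations, so it also holds for differences of solutions. It has the following consequence:

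$$\sup_\varepsilon\|a_\varepsilon\|_M<\infty,\quad a_\varepsilon\to a\text{ in }L^1_{\rm loc}\quad\Longrightarrow\quad\iint f\cdot a_\varepsilon\to\iint f\cdot a.\tag{2.9}$$

Indeed, $B\times a_\varepsilon$ is bounded in $L^2L^2$ and converges locally in measure. It therefore converges weakly in $L^2L^2$.

For a smooth free wave $H=\mathsf E+i\mathsf B$, put

$$\mu=\tfrac12|H|^2,\qquad m=\mathsf E\times\mathsf B,\qquad\Sigma=\mu I-\mathsf E\otimes\mathsf E-\mathsf B\otimes\mathsf B.$$

Its *velocity* is $\omega=m/\mu$, with $\omega=0$ where $H=0$. Conservation of energy and momentum give

$$\partial_t\mu+\nabla\cdot m=0,\qquad\partial_tm+\nabla\cdot\Sigma=0.\tag{2.10}$$

Moreover $|\omega|\le1$ and $|\Sigma|\lesssim\mu$.

## 3. A null-form estimate

**Lemma 3.1.** *For every smooth free wave $H$,*

$$\int_0^T\!\!\iint G_1(x-y)\,\mu(t,y)\,|E(t,x)+\omega(t,y)\times B(t,x)|^2\,dx\,dy\,dt\lesssim R^2\|H_0\|^2.$$

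*Proof.* For $F,H\in\mathbb C^3$, let $N(F,H)=(F\cdot H,F\times H)$, where both products are complex bilinear. Since $\bar H\times H=2im$, the triple product formula gives

$$|H|^2(F-i\omega\times F)=\bar H\times(F\times H)+(F\cdot H)\bar H.$$

The real part of $F-i\omega\times F$ is $E+\omega\times B$. Hence

$$\mu\,|E+\omega\times B|^2\lesssim|N(F,H)|^2.$$

By (2.7) and Minkowski's inequality, it suffices to prove that for $F(t)=S(t)F_0$, with $F_0\in L^2$ arbitrary,

$$\int_{\mathbb R}\iint G_1(z)\,|N(F(t,y+z),H(t,y))|^2\,dz\,dy\,dt\lesssim\|F_0\|^2\|H_0\|^2.\tag{3.1}$$

By density and Fatou's lemma, we may assume that $\hat F_0,\hat H_0\in C_c^\infty(\mathbb R^2\setminus\{0\})$.

The Hermitian matrix $i(\xi/|\xi|)\times$ has eigenvalues $0,\pm1$. Decomposing into its eigenspaces, we reduce to

$$F=\int e^{i(x\cdot\xi-t\kappa|\xi|)}\alpha(\xi)\,d\xi,\qquad H=\int e^{i(y\cdot\eta-t\kappa'|\eta|)}\beta(\eta)\,d\eta.$$

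Here $\alpha,\beta$ are eigenvectors with eigenvalues $\kappa\in\{0,\pm1\}$ and $\kappa'\in\{\pm1\}$. The group velocities are $V=\kappa\xi/|\xi|$ and $V'=\kappa'\eta/|\eta|$. Put $d=V-V'$. Then

$$|N(\alpha,\beta)|\lesssim|d|\,|\alpha|\,|\beta|.\tag{3.2}$$

For $\kappa=0$ this holds because $|d|=1$. Otherwise, $\alpha$ is a multiple of $n(V)=e_3+iV\times e_3$, and $\beta$ is a multiple of $n(V')$. In that case (3.2) follows from $N(n(V'),n(V'))=0$.

Split the double Fourier integral for $N(F(t,y+z),H(t,y))$ as $N_1+N_2$, according to whether $|d_1|\ge|d_2|$ or not. Its phase is

$$y\cdot\zeta+z\cdot\xi-t\Phi,\qquad\zeta=\xi+\eta,\quad\Phi=\kappa|\xi|+\kappa'|\eta|.$$

At fixed $(\zeta,\xi_2)$, we have $\partial\Phi/\partial\xi_1=d_1$. If $\zeta_1\xi_2\eta_2\ne0$, then $d_1=0$ is equivalent to

$$\kappa\xi_1/|\xi_2|=\kappa'(\zeta_1-\xi_1)/|\eta_2|.$$

This equation has at most one solution, so $\xi_1\mapsto\Phi$ is at most two-to-one. Change variables from $\xi_1$ to $\Phi$ and apply Plancherel's theorem in $(t,y,z_2)$. Uniformly in $z_1$,

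$$\|N_1\|^2_{L^2_{t,y,z_2}}\lesssim\iint_{|d_1|\ge|d_2|}\frac{|N(\alpha,\beta)|^2}{|d_1|}\,d\xi\,d\eta\lesssim\|\alpha\|^2\|\beta\|^2.$$

Finally,

$$\int\sup_{z_2}G_1(z)\,dz_1=\int_0^1(4\pi s)^{-1/2}ds<\infty.$$

This bounds the contribution of $N_1$ to (3.1). The argument for $N_2$ is symmetric. ∎

## 4. The local energy identity

The condition $u\times B\in L^2L^2$ is not obviously preserved when $u$ is mollified. The following identity therefore requires proof.

**Lemma 4.1.** *Put $q=(p_0+\frac12|u|^2)u$. In $\mathcal D'((0,T)\times\mathbb R^2)$,*

$$(\partial_t-\Delta)\tfrac12|u|^2=-|\nabla u|^2+f\cdot u-\nabla\cdot(p_1u)-\nabla\cdot q.\tag{4.1}$$

*Proof.* Smooth (2.4) by $g_\varepsilon$ and multiply by $u^\varepsilon$. By the integrability recorded in Section 2, the only limit that needs justification is $f^\varepsilon\cdot u^\varepsilon\to f\cdot u$ in $\mathcal D'$.

Duhamel's formula and (2.5) give $u=v_1+v_2+w$, where

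$$v_2=\tfrac12\int_0^tK_{t-\tau}*f(\tau)\,d\tau,\qquad w=\Lambda\int_0^te^{(t-\tau)\Delta}f(\tau)\,d\tau.$$

The remaining part $v_1$ comes from the datum and the convective term. It belongs to $L^2L^\infty$ by Lemma 2.1.

*Step 1: $\|v_2\|_M<\infty$.* Let $\chi(s,x)=|x|^2/(s+|x|^2)$. Then $0\le\chi\le1$, $\partial_s\chi=-k$, and $|\nabla\chi|\lesssim s^{-1/2}$. For a smooth compactly supported free wave with $\|H_0\|=1$, (2.10) gives

$$\frac d{ds}\int\chi(s,z-x)\mu(t\pm s,z)\,dz=-\int k(s,z-x)\mu(t\pm s,z)\,dz+O(s^{-1/2}).$$

Integrate over $0<s<1$. With $k_{t,x}(\tau,z)=k(|t-\tau|,x-z)$, we obtain

$$\sup_{t\in[0,T],\;x\in\mathbb R^2}\|k_{t,x}^{1/2}\|_M\lesssim1.\tag{4.2}$$

By Cauchy–Schwarz, (2.8) and (4.2),

$$|v_2(t,x)|^2\lesssim\Big(\iint k_{t,x}|B|^2\Big)\Big(\iint k_{t,x}|j|^2\Big)\lesssim R^2\iint k_{t,x}|j|^2.$$

Integrate against $\mu(t,x)$ and use (4.2) again, noting that the kernel is symmetric. This gives $\|v_2\|_M\lesssim R^2$.

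Thus $v=v_1+v_2$ has finite $M$ norm. For a test function $\theta$, apply (2.9) to $a_\varepsilon=(\theta v^\varepsilon)^\varepsilon$. It follows that $f^\varepsilon\cdot v^\varepsilon\to f\cdot v$ in $\mathcal D'$. Also,

$$f\cdot w=f\cdot u-f\cdot v\in L^1L^1.$$

*Step 2: the term $w$.* There is no pressure in the equation for $w$, so we can truncate, in the spirit of [BB]. Put $z=\Lambda^{-1/2}w$ and $\phi=\Lambda^{1/2}f$. Then

$$(\partial_t-\Delta)z=\phi,\qquad z(0)=0,\qquad\phi\cdot z=f\cdot w.$$

Moreover $z\in C([0,T];L^1)$ and $\nabla z\in L^1L^1$.

Let $\Psi_n(z)=n\sqrt{n^2+|z|^2}-n^2$. Its gradient is bounded and equals $z$ times a number in $[0,1]$. Its Hessian lies between $0$ and $I$, and tends to $I$ as $n\to\infty$. The chain rule gives

$$(\partial_t-\Delta)\Psi_n(z^\varepsilon)+\sum_i\Psi_n''(z^\varepsilon)[\partial_iz^\varepsilon,\partial_iz^\varepsilon]=\phi^\varepsilon\cdot\nabla\Psi_n(z^\varepsilon).\tag{4.3}$$

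Integrate over $(0,t)\times\mathbb R^2$. Let $\varepsilon\to0$ and then $n\to\infty$. Fatou's lemma yields

$$\tfrac12\|z(t)\|^2+\int_0^t\|\nabla z\|^2d\tau\le\|f\cdot w\|_{L^1L^1}.$$

Hence $z\in L^2H^1$. We can now take the same two limits in (4.3) by dominated convergence, and obtain

$$(\partial_t-\Delta)\tfrac12|z|^2+|\nabla z|^2=f\cdot w.$$

Consequently

$$f^\varepsilon\cdot w^\varepsilon=(\partial_t-\Delta)\tfrac12|z^\varepsilon|^2+|\nabla z^\varepsilon|^2\to f\cdot w\quad\text{in }\mathcal D'.$$

Adding the result of Step 1 completes the proof. ∎

The terms of (4.1) are derivatives of functions in $L^1(L^1+L^2)$. The identity may therefore be convolved with $g_s$.

## 5. The main estimate

Define

$$W(t,y)=\int\big(1+G_t(y-x)\big)|j(t,x)|^2dx.$$

**Proposition 5.1.** *Every finite-energy solution satisfying (2.1), with $T\le1$, obeys*

$$\|u\|_M+\|W^{1/2}\|_M\le C_R.$$

Set

$$A(t)=1+\|u(t)\|_{H^1}+\|e^{t\Delta}u(t)\|_{L^\infty}.$$

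By Lemma 2.1, $\int_0^TA^2dt\le C_R$. At time $t$ and for $0<s\le t$, we have

$$|u^s|\lesssim A\,\big(1+\log(t/s)\big)^{1/2},\qquad(|u|^2)^t\lesssim A^2.\tag{5.1}$$

For the first bound, estimate $u^s-u^t$ by Cauchy–Schwarz in frequency, using

$$\int_0^\infty(e^{-sr^2}-e^{-tr^2})^2\,\frac{dr}r\le\tfrac12\log(t/s).$$

The second follows from the Gaussian Poincaré inequality

$$(|u|^2)^t-|u^t|^2\le2t\,(|\nabla u|^2)^t\le\|\nabla u\|^2.$$

Introduce the following functions of $(t,s,y)$:

$$Y_0=\tfrac12(|u|^2)^s+\tfrac12|\Pi u^s|^2,\qquad Y_1=u^s+\Pi u^s.$$

The terms containing $\Pi$ are the correction that handles the pressure. For a constant vector $a\in\mathbb R^3$, put

$$D_a=(\partial_t-\partial_s)Y_0-a\cdot(\partial_t-\partial_s)Y_1.$$

**Lemma 5.2.** *For almost every $(t,y)$ and all $|a|\le1$,*

$$\int_0^tD_a\,ds\le-\frac W{4\sigma}+\frac\sigma2\,G_t*|E+a\times B|^2+C_R\big(A^2+\|j\|^2\big).$$

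*Proof.* Write $\nabla\cdot(p_1u)^s=u^s\cdot\nabla p_1^s+\Theta$, where

$$\Theta=\int p_1(x)\,(\nabla g_s)(y-x)\cdot\big(u(x)-u^s(y)\big)\,dx.$$

Smoothing (4.1) and (2.4) gives

$$
\begin{aligned}
D_a={}&-(|\nabla u|^2)^s+(f\cdot u)^s-u^s\cdot\nabla p_1^s-\Theta-\nabla\cdot q^s\\
&+(\Pi u^s-a-\Pi a)\cdot(f^s-\nabla p_1^s+\mathcal C^s).
\end{aligned}
$$

Since $\Pi\nabla p_1^s=\nabla p_1^s$, definition (2.5) turns this into

$$
\begin{aligned}
D_a={}&-(|\nabla u|^2)^s+\big(f\cdot(u-a)\big)^s+(u^s-a)\cdot(K_s*f)-\Theta\\
&-\nabla\cdot q^s+(\Pi u^s-a-\Pi a)\cdot\mathcal C^s.
\end{aligned}\tag{5.2}
$$

The first term is nonpositive. We estimate the others.

*The Lorentz term.* By Ohm's law,

$$f\cdot(u-a)=-\frac{|j|^2}\sigma+j\cdot(E+a\times B)\le-\frac{|j|^2}{2\sigma}+\frac\sigma2|E+a\times B|^2.\tag{5.3}$$

Its contribution to $\int_0^tD_a\,ds$ is therefore at most

$$-\frac{W-\|j\|^2}{2\sigma}+\frac\sigma2\,G_t*|E+a\times B|^2.$$

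*The term containing $K_s$.* We have $\log(t/s)\le\log_+(t/|x|^2)+\log_+(|x|^2/s)$. Substituting $s=|x|^2s'$ and using (2.3), we get

$$\int_0^t\big(1+\log(t/s)\big)^{1/2}k(s,x)\,ds\lesssim\big(1+G_t(x)\big)^{1/2}.$$

Hence, by (5.1), (2.6) and Cauchy–Schwarz,

$$\int_0^t|u^s-a||K_s*f|\,ds\lesssim A\int\big(1+G_t(y-z)\big)^{1/2}|f(z)|\,dz\le AR\,W^{1/2}.\tag{5.4}$$

*The pressure remainder.* Define

$$\gamma_s(y)^2=\int|\nabla u(x)|^2\frac{\sqrt s\,|x-y|}{s+|x-y|^2}\,dx,\qquad\text{so that}\qquad\int_0^\infty\gamma_s(y)^2\frac{ds}s=\pi\|\nabla u\|^2.$$

We claim that

$$\int\frac{|\nabla g_s(y-x)|\,|u(x)-u^s(y)|}{|x-z|}\,dx\lesssim\frac{\gamma_s(y)}{\sqrt s\,(s+|y-z|^2)^{1/2}}.\tag{5.5}$$

By translation and scaling, take $y=0$ and $s=1$, and write $\gamma=\gamma_1(0)$. Let $\langle u\rangle$ be the mean of $u$ over the unit disc. For integers $n\ge1$, the Sobolev–Poincaré inequality and Hölder's inequality give

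$$\|u-\langle u\rangle\|_{L^3(|x|<n)}\lesssim n^{2/3}\|\nabla u\|_{L^{6/5}(|x|<n)}\lesssim n^2\gamma.$$

The last step uses $\||x|^{-1/2}\|_{L^3(|x|<n)}\lesssim n^{1/6}$. Summing over annuli, we obtain first $|(g_1*u)(0)-\langle u\rangle|\lesssim\gamma$, and then

$$\big\|e^{-|x|}\big(u-(g_1*u)(0)\big)\big\|_{L^3}\lesssim\gamma.$$

The $L^{3/2}_x$ norm of $e^{|x|}|\nabla g_1(x)|/|x-z|$ is at most $C(1+|z|^2)^{-1/2}$. Hölder's inequality now proves (5.5).

Insert the formula for $p_1$ into $\Theta$, apply (5.5), and use Cauchy–Schwarz in $s$. By (2.3),

$$\int_0^t|\Theta|\,ds\lesssim\|\nabla u\|\int\Big(\log\Big(1+\frac t{|y-z|^2}\Big)\Big)^{1/2}|f(z)|\,dz\lesssim AR\,W^{1/2}.\tag{5.6}$$

*The convective terms.* Heat kernel bounds and the Calderón–Zygmund estimate for $p_0$ give, for $r=3$ and $r=12$,

$$|\nabla\cdot q^s|+|u^s||\mathcal C^s|\lesssim s^{-1/2-3/r}\|u\|_{L^r}^3.$$

By (2.2),

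$$\int_0^\infty\min\big(s^{-3/2}\|u\|_{L^3}^3,\;s^{-3/4}\|u\|_{L^{12}}^3\big)\,ds\lesssim\|u\|_{L^3}\|u\|_{L^{12}}^2\lesssim\|u\|\|\nabla u\|^2.$$

For the terms containing $a$, use $|\mathcal C^s|\lesssim s^{-3/4}\|u\|_{L^8}^2$. The second line of (5.2) thus contributes at most $C_RA^2$.

Finally, the sum of the contributions (5.4) and (5.6) is at most $W/(4\sigma)+C_RA^2$. ∎

*Proof of Proposition 5.1.* Let $H$ be a smooth compactly supported free wave with $\|H_0\|=1$, so that $\int\mu\,dy=\frac12$. Define

$$Z(t,s)=\int(\mu Y_0-m\cdot Y_1)\,dy,\qquad I(t)=\int_0^tZ(t,s)\,ds.$$

Since $Y_0-|Y_1|\ge\frac12|u^s|^2-2|u^s|\ge\frac14|u^s|^2-4$, we have

$$I(t)\ge-2,\qquad Z(t,0)\ge\tfrac14\int\mu|u|^2dy-2.\tag{5.7}$$

By (5.1), $Z(t,t)\lesssim A^2$. The function $Z$ is bounded by a constant depending on $H$ and $R$, so $I(t)\to0$ as $t\to0$.

The conservation laws (2.10) give

$$(\partial_t-\partial_s)Z=\int\mu\,D_{\omega(t,y)}\,dy+\int\big(m\cdot\nabla Y_0-\Sigma:\nabla Y_1\big)\,dy.\tag{5.8}$$

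Here $D_{\omega(t,y)}$ means the affine function $a\mapsto D_a$ evaluated at $\omega(t,y)$. No derivative falls on $\omega$. We have

$$|\nabla Y_0|\lesssim s^{-3/4}\|u\|_{L^8}^2,\qquad|\nabla Y_1|\lesssim s^{-1/2}\|\nabla u\|.$$

The last integral in (5.8) is therefore $O(s^{-3/4}A^2)$, uniformly in $H$.

Since $\mu$ is bounded and integrable, $\iint\mu W<\infty$. Together with (5.2), (5.4) and (5.6), this shows that the right side of (5.8) is integrable on $\{0<s<t<T\}$. Also, $Z\in W^{1,1}_{\rm loc}$ for $s>0$, and $Z$ is continuous in $s\ge0$. Hence, in $\mathcal D'(0,T)$,

$$I'(t)=2Z(t,t)-Z(t,0)+\int_0^t(\partial_t-\partial_s)Z\,ds.$$

Integrate in $t$, and use (5.7), Lemma 5.2 and $G_t\le G_1$. We obtain

$$
\iint\mu\Big(\frac{|u|^2}4+\frac W{4\sigma}\Big)dy\,dt
\le C_R+\frac\sigma2\int_0^T\!\!\iint G_1(x-y)\,\mu(y)\,|E(x)+\omega(y)\times B(x)|^2dx\,dy\,dt.
$$

Lemma 3.1 bounds the right side by $C_R$. Take the supremum over $H$. ∎

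## 6. Proof of Theorem 1

### The relative energy identity

Let $U,\tilde U$ be finite-energy solutions satisfying (2.1), with $T\le1$. Write $\delta U=U-\tilde U$, and similarly for other quantities. By Proposition 5.1, $\|\delta u\|_M<\infty$.

Take the energy identity for $(\delta u)^\varepsilon$ and let $\varepsilon\to0$, using (2.9) for both Lorentz forces. Add the energy identity for $\delta F$, which follows from (2.7). Now use

$$\delta f=\delta j\times B+\tilde j\times\delta B,\qquad\sigma^{-1}\delta j=\delta E+\delta u\times B+\tilde u\times\delta B.$$

The two terms containing $\delta j\cdot(\delta u\times B)$ cancel. For every $t$, we obtain the relative energy identity (compare [AS])

$$
\begin{aligned}
&\tfrac12\|\delta U(t)\|^2+\int_0^t\big(\|\nabla\delta u\|^2+\sigma^{-1}\|\delta j\|^2\big)d\tau=\tfrac12\|\delta U(0)\|^2\\
&\quad+\int_0^t\!\!\int\Big[-(\delta u\cdot\nabla\tilde u)\cdot\delta u+\delta j\cdot(\tilde u\times\delta B)+(\tilde j\times\delta B)\cdot\delta u\Big]dx\,d\tau.
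\end{aligned}\tag{6.1}
$$

Taking $\tilde U=0$ proves (1.1). In particular $\|U(t)\|$ is continuous, so weak continuity implies strong continuity. Applying this on successive time intervals proves (b) for every finite-energy solution.

### A Hardy inequality

At a time $t>0$ with $0<\|j\|<\infty$, every $\varphi\in H^1$ satisfies

$$\int\frac{|j|^2}W|\varphi|^2dx\le\|\nabla\varphi\|^2+\frac1{4\pi t}\|\varphi\|^2.\tag{6.2}$$

To see this, put $\varrho=|j|^2$. Then $-\Delta W=\varrho-\varrho^t$ and $\varrho^t\le W/(4\pi t)$. If $\varrho\in C_c^\infty$ and $\varphi$ is scalar, integration by parts gives

$$\int\frac{-\Delta W}W\varphi^2=\int\Big(2\varphi\nabla\varphi\cdot\frac{\nabla W}W-\varphi^2\frac{|\nabla W|^2}{W^2}\Big)\le\|\nabla\varphi\|^2.$$

The general case follows by approximating $\varrho$ in $L^1$ by nonnegative functions, applying Fatou's lemma, and summing over components.

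### Stability and uniqueness

Set

$$d_0=\|\delta U(0)\|,\qquad\mathcal D=\|\delta U\|_{L^\infty L^2}+\|\nabla\delta u\|_{L^2L^2}+\|\delta j\|_{L^2L^2},\qquad X=d_0+T^{1/2}\mathcal D.$$

Let $\tilde W$ be the function $W$ associated with $\tilde U$. By (2.7), (2.8) and Proposition 5.1,

$$\|\delta B\|_{L^\infty L^2}+\|\,|\tilde u|\,\delta B\|_{L^2L^2}+\|\tilde W^{1/2}\delta B\|_{L^2L^2}\le C_RX.\tag{6.3}$$

The second term in the brackets of (6.1) therefore contributes at most $C_RX\mathcal D$.

For the third term, split $\delta u(t)=\ell(t)+\varphi(t)$, where $\ell(t)=e^{t\Delta}\delta u(t)$. Lemma 2.1 gives

$$\|\ell\|_{L^2L^\infty}\lesssim d_0+\|\delta(u\cdot\nabla u)\|_{L^{4/3}L^{4/3}}+\|\delta f\|_{L^2L^1}\le C_R\mathcal D.$$

By Plancherel's theorem, $\|\nabla\varphi\|^2+t^{-1}\|\varphi\|^2\le2\|\nabla\delta u\|^2$. Using (6.2) and (6.3), we find

$$
\begin{aligned}
\iint|\tilde j||\delta B||\delta u|
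&\lesssim\|\tilde j\|_{L^2L^2}\|\delta B\|_{L^\infty L^2}\|\ell\|_{L^2L^\infty}+\|\tilde W^{1/2}\delta B\|_{L^2L^2}\|\nabla\delta u\|_{L^2L^2}\\
&\le C_RX\mathcal D.
\end{aligned}
$$

By (2.2), the spatial integral of the first term is at most

$$\tfrac12\|\nabla\delta u\|^2+C\|\nabla\tilde u\|^2\|\delta u\|^2.$$

Gronwall's lemma now gives

$$\mathcal D^2\le C_R\big(d_0^2+d_0\mathcal D+T^{1/2}\mathcal D^2\big).$$

Thus $\mathcal D\le C_Rd_0$ whenever $T\le T_0(R)$. By (1.1), the bound (2.1) holds on every time interval, with a constant depending only on the initial energies and $\sigma$. Iterating over intervals of length $T_0$ proves (c), and in particular uniqueness.

### Existence

First let $U_0\in\mathcal H\cap H^1$. Consider the norm

$$\|U\|_*=\|U\|_{C([0,T];H^1)}+\|u\|_{L^2H^2}.$$

The embeddings $H^2\cdot H^1\subset H^1\subset L^3\cap L^6$, together with (2.2), give for $T\le1$

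$$\|j\|_{L^1H^1}+\|j\times B\|_{L^2L^2}+\|u\cdot\nabla u\|_{L^2L^2}\lesssim T^{1/4}\big(\|U\|_*+\|U\|_*^3\big).$$

Corresponding bounds for differences follow by multilinearity. The Duhamel map for the heat and Maxwell equations is therefore a contraction on a ball, for a time depending only on $\|U_0\|_{H^1}$.

Apply (c) to this local solution and its spatial translates:

$$\|U(t,\cdot+h)-U(t)\|^2\le Ce^{Ct}|h|^2\|\nabla U_0\|^2.$$

The $H^1$ norm thus stays bounded on bounded time intervals, and the solution is global.

For general $U_0\in\mathcal H$, solve with the data $e^{\Delta/n}U_0$. By (c), the solutions $U_n$ are Cauchy in $C([0,T];\mathcal H)$, and $\nabla u_n$ and $j_n$ are Cauchy in $L^2L^2$, for every $T$. The products $j_n\times B_n$, $u_n\times B_n$ and $u_n\cdot\nabla u_n$ converge in $L^2L^1$. The limit is a finite-energy solution with datum $U_0$. ∎

## 7. Proof of Theorem 2

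We return to the original units. We use the classical two-dimensional theory of (MHD); see [ST], whose energy arguments apply on $\mathbb R^2$ and to three-component fields. Divergence-free $L^2$ data have a unique global solution in $C_tL^2\cap L^2_t\dot H^1$. It satisfies the energy equality and depends continuously on the data in these norms. If the data lie in every $H^k$, the solution is smooth in time with values in every $H^k$.

Fix $T$ and $0<\epsilon<1$. Choose $(\tilde u_0,\tilde E_0,\tilde B_0)\in\mathcal H\cap\bigcap_kH^k$ within $\epsilon$ of $(u_0,E_0,B_0)$. Let $(\tilde u,\tilde B)$ solve (MHD) with data $(\tilde u_0,\tilde B_0)$, and put $J=\nabla\times\tilde B$.

The energy controls $J\times\tilde B$ and $\tilde u\cdot\nabla\tilde u$ in $L^{4/3}L^{4/3}$. By Lemma 2.1,

$$\int_0^T\big(\|\nabla\tilde u\|^2+\|J\|^2+\|\tilde u\|_{L^\infty}^2\big)dt\le C_0,\tag{7.1}$$

with $C_0$ independent of $\epsilon$. Below, $O(\cdot)$ and $o(1)$ refer to $c\to\infty$ with $\epsilon$ and $T$ fixed.

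Define

$$\tilde E=c^{-1}(J/\sigma-\tilde u\times\tilde B)+e^{-\sigma c^2t}\tilde E_0,\qquad\tilde j=J+\sigma c\,e^{-\sigma c^2t}\tilde E_0.$$

Then $\tilde U=(\tilde u,\tilde E,\tilde B)$ satisfies Ohm's law exactly. The residuals in the equations for $\partial_t\tilde u$, $\partial_t\tilde E$ and $\partial_t\tilde B$ are

$$-\sigma c\,e^{-\sigma c^2t}\tilde E_0\times\tilde B,\qquad c^{-1}\partial_t(J/\sigma-\tilde u\times\tilde B),\qquad c\,e^{-\sigma c^2t}\nabla\times\tilde E_0.$$

Each is $O(1/c)$ in $L^1L^2$. Also, $\|\tilde j-J\|_{L^1L^\infty}=O(1/c)$.

Put $\delta U=U_c-\tilde U$. By (1.1), $\delta U$ is bounded in $L^\infty L^2$, and $\nabla\delta u$ and $\delta j$ are bounded in $L^2L^2$. Identity (6.1) therefore holds with viscosity $\nu$, with $J$ in place of $\tilde j$ in the last term, and with an error $o(1)$.

Let $e,b$ be the parts of $\delta E,\delta B$ with frequencies $|\xi|\le L:=c^{1/4}$. The high frequencies are negligible in the last term of (6.1):

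$$\Big|\int_0^t\!\!\int\big(J\times(\delta B-b)\big)\cdot\delta u\Big|\le L^{-1}\int_0^T\|\delta B\|\,\|\nabla(J\times\delta u)\|\,d\tau=o(1).$$

For the low frequencies, Maxwell's equations give

$$\frac1c\frac d{dt}\langle e,\nabla\times b\rangle=\|\nabla b\|^2-\langle\delta j,\nabla\times b\rangle-\|\nabla\times e\|^2,$$

up to a term that is $o(1)$ in $L^1(0,T)$. After integration in time, the boundary terms are $O(L/c)$. By Ohm's law, $c\,\delta E$ is bounded in $L^2L^2+L^\infty L^1$. Bernstein's inequality then gives $\|\nabla\times e\|_{L^2L^2}=O(L^2/c)$. Consequently, uniformly in $t\le T$,

$$\int_0^t\|\nabla b\|^2d\tau\le\int_0^t\|\delta j\|^2d\tau+o(1).\tag{7.2}$$

For any $\eta>0$, (2.2) and Young's inequality give

$$
\begin{aligned}
\Big|\int(J\times b)\cdot\delta u\Big|&\le\eta\big(\|\nabla b\|^2+\|\nabla\delta u\|^2\big)+C_\eta\|J\|^2\|\delta U\|^2,\\
\Big|\int\delta j\cdot(\tilde u\times\delta B)\Big|&\le\eta\|\delta j\|^2+C_\eta\|\tilde u\|_{L^\infty}^2\|\delta U\|^2.
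\end{aligned}
$$

Treat the convective term as in Section 6, and choose $\eta$ small. Gronwall's lemma, (7.1) and (7.2) yield

$$\limsup_{c\to\infty}\big(\|\delta U\|_{L^\infty L^2}+\|\nabla\delta u\|_{L^2L^2}\big)\le C\epsilon,$$

with $C$ independent of $\epsilon$. Let $\epsilon\to0$ and use continuous dependence for (MHD). ∎

## 8. The solenoidal Ohm's law

A second standard form of the system [AS, AG] uses

$$j=\sigma\big(cE+\mathbb P(u\times B)\big),\qquad\nabla\cdot E=0.$$

For this law, we add $\nabla\cdot E=0$ to the definition of $\mathcal H$. We also add $u\times B\in L^2L^2$ to the definition of a solution; for (NSM) this condition was automatic.

**Theorem 3.** *With these conventions, Theorems 1 and 2 hold for the solenoidal law.*

*Proof.* Sections 2–4 used Ohm's law only to obtain $u\times B\in L^2L^2$. In (5.3) there is now an additional term $-j\cdot h$, where $h=(I-\mathbb P)(u\times B)$.

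Since $j$ is divergence-free and $h$ is a gradient, the div–curl theorem [CLMS] bounds the Hardy space norm of $j\cdot h$ by $C\|j\|\|h\|$. The kernel $G_t(x)=G_1(x/\sqrt t)$ has a finite BMO norm independent of $t$, because $G_1-(2\pi)^{-1}\log_+(1/|x|)$ is bounded. By duality,

$$|G_t*(j\cdot h)|\lesssim\|j\|\,\|u\times B\|.$$

The proof of Proposition 5.1 therefore gives

$$\|u\|_M^2+\|W^{1/2}\|_M^2\le C_R\big(1+\|u\times B\|_{L^2L^2}\big)<\infty.$$

By (2.8), the middle expression is at most $C_R(1+\|u\|_M)$. Absorbing $\|u\|_M$ recovers Proposition 5.1.

Identity (6.1) is unchanged, because $\delta j$ is divergence-free. The local $H^1$ theory is unchanged, because $\mathbb P$ is bounded on $H^1$ and $L^3$. The uniform $L^2L^2$ bound on $u_n\times B_n$ passes to the limit. In Section 7, replace $\tilde u\times\tilde B$ by $\mathbb P(\tilde u\times\tilde B)$ in the definition of $\tilde E$. ∎
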